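\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\title[Base point freeness and sections of del Pezzo fibrations]{The base point free theorem for smooth threefolds and del Pezzo fibrations without sections}
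\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth projective threefold in characteristic two on which the base point free theorem of Kawamata and Shokurov fails. It carries a del Pezzo fibration with integral fibres whose fibre class is twice a Cartier divisor, so that the fibration has no section. We also construct regular del Pezzo surfaces without rational points over $C_1$-fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field, and let $N$ be a nef Cartier divisor such that $N-K_X$ is ample. In characteristic zero, the base point free theorem of Kawamata and Shokurov states that $|mN|$ is base point free for every sufficiently large integer $m$ \cite[Theorem 3.3]{KM98}. Having all large $m$, and not only the sufficiently divisible ones, is what makes line bundles descend along extremal contractions \cite[Theorem 3.7(4)]{KM98}. In characteristic $p>0$, the same statement holds for smooth surfaces (see \cite{Tan15}) and for klt threefolds when $p$ is large \cite{Ber21}, while semi-ampleness is known for klt threefolds when $p>5$ (see \cite{Kee99, BW17}). On the other hand, Tanaka found singular klt threefolds in characteristics two and three for which descent fails \cite{Tan20}.

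This article concerns smooth threefolds. Our first result is that the base point free theorem does not hold for them in general.

\begin{theorem}[Theorem \ref{t bpf}]\label{i bpf}
Over every algebraically closed field of characteristic two, there exist a smooth projective threefold $X$ and a nef Cartier divisor $N$ on $X$ such that $N-K_X$ is ample and
\[
H^0(X, \MO_X(mN))=0 \qquad \text{for every odd integer } m.
\]
\end{theorem}

The divisor $N$ is semi-ample. It is one half of a fibre of a Mori fibre space which has no multiple fibres.

\begin{theorem}[Proposition \ref{p mfs}, Proposition \ref{p half}, Theorem \ref{t bpf}]\label{i fib}
Over every algebraically closed field of characteristic two, there exists a Mori fibre space $f\colon X \to B$ from a smooth projective threefold onto a curve of genus one with the following properties.
\begin{enumerate}
\item Every closed fibre is an integral non-normal surface of anticanonical degree two.
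\item Some fibre is linearly equivalent to $2N$ for a Cartier divisor $N$ on $X$.
\item Every curve on $X$ has even degree over $B$. In particular $f$ has no section, although it has one over the completed local ring of each closed point of $B$.
\end{enumerate}
\end{theorem}

The characteristic and the degree in Theorem \ref{i fib} are the only possible ones: if the fibre class of a Mori fibre space from a smooth projective threefold onto a curve is divisible by $r \geq 2$ in characteristic $p>0$, then $p=r=2$ and the fibres have degree two (Proposition \ref{p optimal}).

A smooth del Pezzo surface over a $C_1$-field has a rational point \cite{Man66, CT87}, and so does a smooth projective separably rationally connected variety over the function field of a curve over an algebraically closed field \cite{GHS03, dJS03}. By Theorem \ref{i fib}(3), smoothness cannot be weakened to regularity for del Pezzo surfaces. There are also examples with a local obstruction, and these exist over many more fields.

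\begin{theorem}[Proposition \ref{p surface}, Theorem \ref{t points}]\label{i points}
Let $k$ be a field of characteristic two with a non-trivial discrete valuation. Then there is a geometrically integral regular del Pezzo surface $S$ over $k$ with $\rho(S)=1$ and $K_S^2=2$ all of whose closed points have even degree.
\end{theorem}

Taking products with projective spaces, we obtain the following. The fields in question are $C_1$ by theorems of Tsen and Lang \cite{Lan52}.

\begin{corollary}\label{i C1}
Let $\F$ be an algebraically closed field of characteristic two, and let $k$ be the function field of a curve over $\F$ or the field of Laurent series over $\F$. For every $n \geq 2$, there is a geometrically integral regular Fano variety of dimension $n$ over $k$ without a $k$-rational point.
\end{corollary}

\begin{remark}\label{r conflict}
These results contradict statements in the literature. Addressing a question raised by \cite[Remarks 1.2]{Kol91}, Fanelli and Schr\"oer assert that a regular del Pezzo surface of Picard number one over a field $k$ with $[k:k^p] \leq p$ is geometrically normal \cite[Theorem 14.1]{FS20}. The generic fibre in Theorem \ref{i fib} is a counterexample. We have not located the step of \cite{FS20} that fails. That assertion is used by Bernasconi and Tanaka in \cite[Theorem 1.4, Theorem 1.5(1), Corollary 1.6]{BT24} to obtain rational points, sections and descent of line bundles, and these three statements are false in characteristic two. The proofs of Theorems \ref{i bpf}, \ref{i fib} and \ref{i points} are direct computations which use no classification result.
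\end{remark}

Our varieties are quotients of families of quadric cones by derivations, and the construction draws on several earlier works. The general theory of such quotients is found in \cite{Eke87}, and the diagonal quotient of a product with an elliptic curve is modelled on the quasi-hyperelliptic surfaces of \cite{BM76}. Schr\"oer \cite{Sch07} twisted a non-normal del Pezzo surface of Reid \cite{Rei94} to obtain a normal del Pezzo surface with $H^1(\MO) \neq 0$ and one singular point. Maddock \cite{Mad16} obtained the first regular del Pezzo surfaces with $H^1(\MO)\neq 0$, as quotients of quadrics over fields of higher degree of imperfection; see \cite{BM24} for the structure of such surfaces. Derivations which act non-trivially on the field of constants are used by Tanaka in \cite{Tan26}, and the irregular Fano fourfold of Waldron and Witaszek \cite{WW26} is, like our threefold, a smooth quotient of a singular variety.

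\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item We fix a ground field $k$. Its characteristic is two, except in Subsection \ref{ss optimal}. A \emph{variety} is a separated integral $k$-scheme of finite type. We allow varieties of dimension zero, and we do not require geometric integrality.
\item Intersection numbers, Euler characteristics and dualising sheaves are taken over $k$. Linear and numerical equivalence are written $\sim$ and $\equiv$.
\item A \emph{regular Fano variety} is a regular projective variety $S$ with $H^0(S,\MO_S)=k$ and $-K_S$ ample. In dimension two it is called a \emph{regular del Pezzo surface}.
\item Let $k$ be algebraically closed. A morphism $f\colon X \to B$ from a smooth projective threefold to a smooth projective curve is a \emph{Mori fibre space} if $f_*\MO_X=\MO_B$, $-K_X$ is $f$-ample and $\rho(X/B)=1$.
\end{enumerate}

\subsection{Quotients by derivations}

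The results of this subsection are standard (cf.\ \cite{Eke87}, \cite[Section 2]{WW26}). We prove them because we apply them to singular varieties.

\begin{lemma}\label{l local}
Let $A$ be a ring of characteristic two and let $D$ be a derivation of $A$ with $D^2 \in A\cdot D$. Assume that $D(u)$ is a unit for some $u \in A$, and set $R:=\Ker D$.
\begin{enumerate}
\item We have $u^2 \in R$, and $1,u$ is a basis of the $R$-module $A$.
\item Let $I \subset A$ be an ideal with $D(I) \subset I$, and set $J := I \cap R$. Then $I=J \oplus Ju=JA$, and hence $A/I = R/J \oplus (R/J)u$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $b \in A$ we have $(bD)^2=bD(b)D+b^2D^2 \in A \cdot D$. We may therefore replace $D$ by $D(u)^{-1}D$ and assume $D(u)=1$. Writing $D^2=cD$ and evaluating at $u$, we get $c=0$. For $a \in A$, both $D(a)$ and $a+D(a)u$ then lie in $R$, and
\[
a = (a+D(a)u)+D(a)u.
\]
If $r_0+r_1u=0$ with $r_0,r_1 \in R$, then applying $D$ gives $r_1=0$, and so $r_0=0$. This proves (1). If $a \in I$, then $D(a)$ and $a+D(a)u$ lie in $J$, which proves (2).
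\end{proof}

\begin{definition}\label{d free}
Let $Y$ be a variety and let $\mathcal L$ be an invertible sheaf on $Y$. A $k$-derivation $\theta\colon \MO_Y \to \mathcal L$ is \emph{free} if every point has an affine open neighbourhood $\Spec A$ with a generator $\ell$ of $\mathcal L$ such that $D=\ell^{-1}\theta$ satisfies the assumptions of Lemma \ref{l local}. An ideal sheaf is \emph{$\theta$-stable} if it is preserved by these derivations $D$. We write $Y/\theta$ for the topological space of $Y$ equipped with the sheaf of rings $\Ker\theta$.
\end{definition}

\begin{proposition}\label{p quotient}
Let $Y$ be a projective variety with a free derivation $\theta\colon \MO_Y \to \mathcal L$, and let $\pi\colon Y \to V:=Y/\theta$ be the natural morphism.
\begin{enumerate}
\item $V$ is a projective variety, and $\pi$ is a finite flat homeomorphism of degree two.
\item $\mathcal M := \pi_*\MO_Y/\MO_V$ is invertible and $\pi^*\mathcal M \simeq \mathcal L$.
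\item If $V$ is regular, then $\pi^*\omega_V \simeq \omega_Y \otimes \mathcal L$.
\item An effective Cartier divisor on $Y$ with $\theta$-stable ideal is the pullback of a unique effective Cartier divisor on $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use local data $A$, $D$, $u$, $R$ as in Lemma \ref{l local}.

We prove (1). The ring $R$ contains $k$ and all squares of $A$, so $\Spec A \to \Spec R$ is a universal homeomorphism. The kernel of $D$ on $A_a$ is $R_{a^2}$, so $V$ is an integral scheme. By Lemma \ref{l local}(1), $\pi$ is finite and flat of degree two. Hence $V$ is of finite type by the Artin--Tate lemma, and it is proper because $Y$ is. The square of an ample invertible sheaf on $Y$ has transition functions in $\MO_V$. It is thus the pullback of an invertible sheaf on $V$, which is ample as $\pi$ is finite and surjective.

The sheaf $\mathcal M$ is locally free on the class of $u$, and $\theta$ sends $u$ to a generator of $\mathcal L$. This gives (2).

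We prove (3). The $A$-module $\Hom_R(A,R)$ is freely generated by $\partial_u\colon r_0+r_1u \mapsto r_1$. Replacing $u$ by $r_0+r_1u$ with $r_1 \in R^\times$ multiplies $\partial_u$ by $r_1^{-1}$. Hence $\omega_{Y/V} \simeq \pi^*\mathcal M^{-1} \simeq \mathcal L^{-1}$, and (3) follows from duality for $\pi$.

In (4), Lemma \ref{l local}(2) shows that the ideal $\mathcal I$ of the divisor is generated by $\mathcal J := \mathcal I \cap \MO_V$. Since $\pi$ is faithfully flat, $\pi^*\mathcal J \simeq \mathcal I$, the ideal $\mathcal J$ is invertible, and it is the only ideal generating $\mathcal I$.
\end{proof}

\section{Regular quotients of families of quadric cones}

In this section we give the construction common to all our examples. The main point is that the quotient is regular even along the vertices of the cones (Proposition \ref{p regular}).

\subsection{The derivation}

\begin{notation}\label{n main}
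Let $T$ be a regular projective variety with $\omega_T \simeq \MO_T$. Let $\delta\colon \MO_T \to \MO_T$ be a free derivation with $\delta^2=\epsilon\delta$, where $\epsilon \in \{0,1\}$. Fix $\beta \in k$. We set
\[
Q := \{z^2=xy\} \subset \PP^3_{[x:y:z:w]}, \qquad Y := Q \times_k T,
\]
and we denote by $\MO_Y(1)$ the pullback of $\MO_Q(1)$. The cone $Q$ is geometrically integral and smooth outside its vertex $[0:0:0:1]$. In particular $Y$ is a variety.

Define a $k$-derivation $\theta$ of $\MO_T[x,y,z,w]$, homogeneous of degree one, by
\begin{equation}\label{e theta}
\begin{gathered}
\theta(x)=\theta(y)=0, \qquad \theta(z)=w^2+\epsilon xz, \qquad \theta(w)=y^2+\epsilon xw+\beta x^2,\\
\theta(a)=x\,\delta(a) \quad \text{for } a \in \MO_T.
\end{gathered}
\end{equation}
As $\theta(z^2-xy)=0$, it induces a derivation $\theta\colon \MO_Y \to \MO_Y(1)$. The charts $\{\ell \neq 0\}$ with $\ell \in \{x,y,w\}$ cover $Y$, and on each of them we put $D_\ell := \ell^{-1}\theta$.
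\end{notation}

\begin{lemma}\label{l free}
The derivation $\theta\colon \MO_Y \to \MO_Y(1)$ of Notation \ref{n main} is free.
\end{lemma}

\begin{proof}
The derivations $\theta^2$ and $\epsilon x\theta$ agree on $x,y,z,w$ and on $\MO_T$, so they are equal. It follows that
\[
D_\ell^2 = \left(\frac{\theta(\ell)}{\ell^2}+\frac{\epsilon x}{\ell}\right)D_\ell.
\]
It remains to find, at each point of $Y$, a function on which some $D_\ell$ takes a unit value. Where $x \neq 0$, a function on $T$ will do, because $D_x$ restricts to $\delta$. At a point with $x=0$ we have $z=0$. If moreover $w \neq 0$, then
\begin{equation}\label{e unit}
D_w\left(\frac zw\right) = 1+\frac{z(y^2+\beta x^2)}{w^3}
\end{equation}
is a unit at this point. If $x=z=w=0$, then
\[
D_y\left(\frac wy\right) = 1+\frac{\epsilon xw+\beta x^2}{y^2}
\]
is a unit at this point.
\end{proof}

\subsection{Regularity of the quotient}

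\begin{proposition}\label{p regular}
In Notation \ref{n main}, let $\pi\colon Y \to V:=Y/\theta$ be the quotient and put $C := T/\delta$. Let $Y^\circ := \{x \neq 0\} \simeq \A^2_T$ and $V^\circ := \pi(Y^\circ)$.
\begin{enumerate}
\item $V$ is regular.
\item $\pi^*\omega_V \simeq \MO_Y(-1)$.
\item The projection $Y \to T$ induces a morphism $V \to C$, and $Y^\circ \simeq V^\circ \times_C T$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove (1). Outside $\{x=y=z=0\}$, the variety $Y$ is smooth over $T$ and hence regular. As regularity descends under faithfully flat morphisms, it suffices to treat a point $P \in \{x=y=z=0\}$. Let $P' \in T$ be its image, and set
\[
A := \MO_{Y,P}, \qquad R := \MO_{V,\pi(P)}, \qquad u := \frac zw, \qquad I := \left(\frac xw, \frac yw\right) \subset A.
\]
By (\ref{e unit}), $D_w(u)$ is a unit. We have
\[
D_w\left(\frac xw\right)=\frac{\theta(w)}{w^2}\cdot\frac xw, \qquad
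D_w\left(\frac yw\right)=\frac{\theta(w)}{w^2}\cdot\frac yw,
\]
so Lemma \ref{l local}(2) applies to $I$ and $J := I \cap R$.

By flatness, $J \otimes_R A \simeq I$. Tensoring with the residue field of $A$ and using Nakayama's lemma, we see that $J$ is generated by two elements. Next, $u^2=xy/w^2$ lies in $I$. Therefore the ideal generated by $u$ in $A/I = R/J \oplus (R/J)u$ is the second summand, and
\[
R/J \simeq A/(I+Au) \simeq \MO_{T,P'}.
\]
This is a regular local ring of dimension $\dim A-2=\dim R-2$. Hence the maximal ideal of $R$ is generated by $\dim R$ elements, which proves (1).

Adjunction on $\PP^3_T$ gives $\omega_Y \simeq \MO_Y(-2)$, so (2) follows from (1) and Proposition \ref{p quotient}(3).

We prove (3). Since $\theta$ kills $\MO_C$, we get a morphism $V \to C$. Take a local section $u$ of $\MO_T$ such that $\delta(u)=D_x(u)$ is a unit. By Lemma \ref{l local}(1), the elements $1,u$ form a local basis both of $\MO_T$ over $\MO_C$ and of $\MO_{Y^\circ}$ over $\MO_{V^\circ}$. Hence $Y^\circ \to V^\circ \times_C T$ is an isomorphism.
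\end{proof}

\section{A del Pezzo fibration whose fibre is divisible by two}

Throughout this section $k$ is algebraically closed. We apply the construction to an ordinary elliptic curve and then divide by a free involution. This gives Theorems \ref{i bpf} and \ref{i fib}.

\subsection{The Mori fibre space}

\begin{notation}\label{n E}
Let $E$ be the elliptic curve with Weierstrass equation
\[
r^2+hr=h^3+h
\]
in the coordinates $(h,r)$, and let $O$ be its origin. Its discriminant is $1$ and its invariant differential is $dh/h$. Let $\delta$ be the dual vector field. It vanishes nowhere, it is invariant under translations, and $\delta(h)=h$. The global vector fields $\delta^2$ and $\delta$ agree on $h$, so $\delta^2=\delta$.

The point $P:=(0,0)$ has order two, and $\dv(h)=2P-2O$. Let $\tau$ be the translation by $P$. The line $r=\lambda h$ meets $E$ in $P$ and in two further points, whose $h$-coordinates are the roots of $h^2+(\lambda^2+\lambda)h+1$. As $h$ is invariant under negation, we get
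\[
\tau^*h=h^{-1}.
\]

We use Notation \ref{n main} with $T=E$, $\epsilon=1$ and $\beta=0$, so that
\[
\theta(z)=w^2+xz, \qquad \theta(w)=y^2+xw, \qquad \theta(h)=xh.
\]
Let $q\colon Y=Q \times E \to E$ be the projection. Define an involution $\sigma$ of $Y$ by
\[
\sigma([x:y:z:w],\,e) := ([x:y+x:z+x:w+x],\,\tau(e)).
\]
The substitution preserves $z^2-xy$, $w^2+xz$ and $y^2+xw$. Hence $\sigma$ is well defined and commutes with $\theta$. Thus $\sigma$ and $\tau$ induce involutions of $V=Y/\theta$ and $C=E/\delta$. These have no fixed points, because $\tau$ has none on $E$. We set
\[
X := V/\langle\sigma\rangle, \qquad B := C/\langle\tau\rangle.
\]
The quotient morphisms $\varphi\colon Y \to X$ and $\psi\colon E \to B$ are finite and flat of degree four. The morphism $V \to C$ induces $f\colon X \to B$ with $f\circ\varphi=\psi\circ q$.
\end{notation}

\begin{proposition}\label{p mfs}
In Notation \ref{n E}, the following assertions hold.
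\begin{enumerate}
\item $X$ is a smooth projective threefold with $\varphi^*\omega_X \simeq \MO_Y(-1)$, and $B$ is a smooth projective curve of genus one.
\item Every closed fibre $F$ of $f$ is integral and non-normal, its normalisation is $Q$, and $K_X^2\cdot F=2$.
\item $f$ is a Mori fibre space.
\end{enumerate}
\end{proposition}

\begin{proof}
The morphisms $V \to X$ and $C \to B$ are \'etale double covers, and $E \to C$ is the relative Frobenius morphism. So (1) follows from Proposition \ref{p regular}(1) and (2).

We prove (2). Let $F$ be the fibre over $\psi(e)$, where $e \in E(k)$. As a set, $\varphi^{-1}(F)$ is $Q \times \{e,\tau(e)\}$, and $\sigma$ exchanges the two components. Thus $\varphi$ restricts to a finite surjection $\nu\colon Q \times \{e\} \to F$, and $F$ is irreducible.

The morphism $V \to X \times_B C$ is a morphism of $\Z/2\Z$-torsors over $X$, and so it is an isomorphism. Setting $X^\circ := \varphi(Y^\circ)$, we deduce from Proposition \ref{p regular}(3) that $Y^\circ \simeq X^\circ \times_B E$. Taking fibres over $e$, we find that $\nu$ is an isomorphism over $F \cap X^\circ$. Hence $F$ is generically reduced. Being a divisor on a smooth variety, $F$ is integral, and $\nu$ is its normalisation.

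By (1), $\nu^*\omega_F \simeq \MO_Q(-1)$, so $K_X^2 \cdot F=2$. Since $\omega_Q \simeq \MO_Q(-2)$, the morphism $\nu$ is not an isomorphism. This proves (2).

We prove (3). The morphism $f$ is flat with integral fibres, so $f_*\MO_X=\MO_B$. By (1), $-K_X$ is ample on each fibre. We have $\Pic Q \simeq \Z$ and $H^1(Q,\MO_Q)=0$, and therefore $\Pic Y \simeq \Z \times \Pic E$ \cite[Exercise III.12.6]{Har77}. Then $\rho(X) \leq \rho(Y)=2$, which gives $\rho(X/B)=1$.
\end{proof}

\subsection{One half of a fibre}

\begin{proposition}\label{p half}
In Notation \ref{n E}, there exist a Cartier divisor $N$ on $X$ and a closed fibre $F$ of $f$ such that $2N \sim F$ and $\varphi^*N \sim q^*(2O)$.
\end{proposition}

\begin{proof}
Put
\[
g := y+z+w, \qquad \gamma := hg+(g+x).
\]

\medskip
\noindent\textbf{Step 1.} \emph{We have $\theta(\gamma)=g\gamma$ and $\sigma^*\gamma=\gamma/h$.}

Using $z^2=xy$, we compute
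\[
\theta(g)=w^2+xz+y^2+xw=g(g+x).
\]
Hence $\theta(g+x)=g\cdot(g+x)$ and $\theta(hg)=xhg+hg(g+x)=g\cdot hg$. Adding these gives the first identity. Since $\sigma^*g=g+x$ and $\sigma^*h=h^{-1}$, we have $\sigma^*\gamma=h^{-1}(g+x)+g=\gamma/h$.

\medskip
\noindent\textbf{Step 2.} \emph{Construction of $N$.}

Let $Z_Y$ be the Cartier divisor $\{x=0\}$ on $Y$. Let $\Gamma_Y$ be the effective Cartier divisor defined by the linear form $\gamma$ on $Q \times (E \setminus \{O\})$ and by $\gamma/h$ on $Q \times (E \setminus \{P\})$. The two definitions agree on the overlap, where $h$ is a unit.

By Step 1, $\sigma$ exchanges these two open sets together with their equations. So $\Gamma_Y$ is $\sigma$-invariant. On the first open set, its ideal is $\theta$-stable because
\[
D_\ell\left(\frac{\gamma}{\ell}\right)=\left(\frac g\ell+\frac{\theta(\ell)}{\ell^2}\right)\frac{\gamma}{\ell}.
\]
Applying $\sigma$, we get the same conclusion on the second. Likewise $Z_Y$ is $\sigma$-invariant with $\theta$-stable ideal, as $\sigma^*x=x$ and $\theta(x)=0$.

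By Proposition \ref{p quotient}(4) and Galois descent along $V \to X$, there are effective Cartier divisors $\Gamma$ and $Z$ on $X$ with $\varphi^*\Gamma=\Gamma_Y$ and $\varphi^*Z=Z_Y$. We set $N := \Gamma-Z$. By the definition of $\Gamma_Y$,
\begin{equation}\label{e div}
\dv_Y(\gamma/x)=\varphi^*N-q^*(2O).
\end{equation}

\medskip
\noindent\textbf{Step 3.} \emph{The divisor $2N$ is linearly equivalent to a fibre.}

We have $\dv(h+1)=e+e'-2O$ for $e:=(1,0)$ and $e':=(1,1)$. The translation $\tau$ preserves the set $\{h=1\}$ and has no fixed point, so $\tau(e)=e'$. Let $F$ be the fibre of $f$ over $\psi(e)$. Then $\varphi^*F=q^*(2e+2e')$.

Consider the rational function
\[
\xi := \frac{\gamma}{(h+1)x}
\]
on $Y$. It is $\sigma$-invariant, because $\sigma^*$ divides both $\gamma$ and $h+1$ by $h$. Its square is killed by $\theta$, so $\xi^2$ is a rational function on $X$. By (\ref{e div}),
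\[
\varphi^*\dv_X(\xi^2)=2\varphi^*N-2q^*(e+e')=\varphi^*(2N-F).
\]
Pullback of divisors by $\varphi$ is injective, and hence $\dv_X(\xi^2)=2N-F$.
\end{proof}

\subsection{Base point freeness and sections}

\begin{theorem}\label{t bpf}
Let $f\colon X \to B$ and $N$ be as in Proposition \ref{p half}.
\begin{enumerate}
\item $N$ is nef and $N-K_X$ is ample.
\item If $m$ is odd, then no effective divisor is numerically equivalent to $mN$. In particular $H^0(X,\MO_X(mN))=0$.
\item $N$ has degree zero on every curve contracted by $f$, but it is not numerically equivalent to the pullback of a Cartier divisor on $B$.
\item Every curve on $X$ has even degree over $B$, and so $f$ has no section.
\item For every closed point $b \in B$, $f$ has a section over $\Spec \widehat{\MO}_{B,b}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The divisor $N$ is nef because $2N \sim F$. The pullback of $\MO_X(N-K_X)$ by the finite surjection $\varphi$ is $\MO_Q(1) \boxtimes \MO_E(2O)$, which is ample. This proves (1).

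Let $G \equiv mN$ be an effective divisor. Its restriction to a general fibre is effective and numerically trivial, hence zero. So $G$ is supported on fibres. As all the fibres are integral, $G$ is a sum of $j$ fibres for some integer $j \geq 0$. Then $mN \equiv 2jN$, and $N \not\equiv 0$ forces $m=2j$. This proves (2).

The pullback of a divisor of degree $j$ on $B$ is numerically equivalent to $2jN$. Together with $2N \sim F$, this gives (3). The degree over $B$ of a curve $\Sigma \subset X$ is $F\cdot\Sigma=2(N\cdot\Sigma)$, which gives (4). Finally, each closed fibre is reduced and so contains a closed point at which $f$ is smooth. Hensel's lemma then gives (5).
\end{proof}

\subsection{Restrictions on the characteristic and the degree}\label{ss optimal}

In this subsection the characteristic $p>0$ is arbitrary. We use the following consequence of the classification of Bernasconi and Tanaka \cite[Theorem 1.1]{BT24}, which in this case rests on \cite{BM24}.
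\begin{itemize}
\item[$(*)$] If $S$ is a geometrically integral regular del Pezzo surface with $H^1(S,\MO_S) \neq 0$, then $p=2$ and $K_S^2 \leq 2$.
\end{itemize}
The classification applies because such a surface is not geometrically normal: otherwise it would be geometrically canonical \cite[Theorem 3.3]{BT22}, and $H^1(S,\MO_S)$ would vanish. The statement $(*)$ concerns arbitrary ground fields and is not one of those discussed in Remark \ref{r conflict}.

\begin{proposition}\label{p optimal}
Let $f\colon X \to B$ be a Mori fibre space from a smooth projective threefold onto a curve, and let $F$ be a closed fibre. Assume that $F \equiv rN$ for a Cartier divisor $N$ and an integer $r \geq 2$. Then $p=2$, $r=2$ and $K_X^2\cdot F=2$.
\end{proposition}

\begin{proof}
The generic fibre $S$ is a regular del Pezzo surface, and it is geometrically integral because the base is a curve \cite[Chapter 7]{Bad01}. Since $N^2$ is numerically trivial, the Riemann--Roch formula shows that $\chi(\MO_X)-\chi(\MO_X(-jN))$ is a linear function of $j$. Therefore
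\[
1-h^1(S,\MO_S)=\chi(\MO_F)=\chi(\MO_X)-\chi(\MO_X(-F))=r\bigl(\chi(\MO_X)-\chi(\MO_X(-N))\bigr).
\]
As $r \geq 2$, we get $H^1(S,\MO_S) \neq 0$. By $(*)$, $p=2$ and $0<K_X^2\cdot F \leq 2$. We conclude by noting that $r$ divides $K_X^2\cdot F$.
\end{proof}

\section{Regular del Pezzo surfaces without rational points}

We return to an arbitrary field $k$ of characteristic two, and we apply the construction with $T$ of dimension zero.

\subsection{The surfaces}

\begin{notation}\label{n S}
Take $t \in k \setminus k^2$ and $\beta \in k$. Let $L := k(s)$ with $s^2=t$, and let $\delta$ be the $k$-derivation of $L$ with $\delta(s)=1$. We use Notation \ref{n main} with $T=\Spec L$ and $\epsilon=0$, and we write $\pi\colon Y=Q_L \to S(t,\beta)$ for the quotient by $\theta$.
\end{notation}

\begin{proposition}\label{p surface}
The surface $S:=S(t,\beta)$ has the following properties.
\begin{enumerate}
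\item $S$ is a regular del Pezzo surface over $k$ with $\rho(S)=1$ and $K_S^2=2$.
\item $S$ is geometrically integral but not geometrically normal.
\item $h^1(S,\MO_S)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{p regular}, $S$ is regular and $\pi^*\omega_S \simeq \MO_Y(-1)$. Hence $-K_S$ is ample. We have $H^0(S,\MO_S)=\Ker(\delta\colon L \to L)=k$ and $\rho(S) \leq \rho(Y)=1$. Computing over $k$, we get $2K_S^2=(\MO_Y(1))^2=2[L:k]=4$. This proves (1).

By Proposition \ref{p regular}(3), a dense open subset of $S$ becomes isomorphic to $\A^2_L$ over $L$. Hence $S$ is geometrically integral, and $Q_L \to S_L$ is finite and birational. It is not an isomorphism, since $K_Q^2=8$. This proves (2).

The sheaf $\mathcal M$ of Proposition \ref{p quotient}(2) is numerically equivalent to $-K_S$. By the Riemann--Roch formula,
\[
2=\chi(\MO_Y)=\chi(\MO_S)+\chi(\mathcal M)=2\chi(\MO_S)+K_S^2,
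\]
so $\chi(\MO_S)=0$. As $H^2(S,\MO_S)=0$ by Serre duality, we get (3).
\end{proof}

In the numbering of \cite{BT24}, these are surfaces of type 1-2-i, whose existence is listed there as unknown.

\subsection{Rational points}

\begin{lemma}\label{l equation}
If $S(t,\beta)$ has a $k$-rational point, then there are $a,c,d \in k$ such that
\begin{equation}\label{e additive}
d=a^4+t^2c^8+t^6d^8+\beta.
\end{equation}
\end{lemma}

\begin{proof}
The fibre of $\pi$ over a $k$-rational point is an $L$-scheme of degree two over $k$. It is therefore a reduced point $P \in Y$ with residue field $L$. Choose $\ell \in \{x,y,w\}$ which does not vanish at $P$. The ideal of $P$ is generated by elements of $\Ker D_\ell$, so $D_\ell$ induces a $k$-derivation of the residue field $L$. This derivation is non-zero, since $\theta$ is free. Hence $D_\ell(s)=x/\ell$ does not vanish at $P$.

We may thus take $\ell=x$, and the induced derivation is then $\delta$. Let $\eta,\zeta \in L$ be the values of $z/x$ and $w/x$ at $P$. The value of $y/x$ is $\eta^2$, so (\ref{e theta}) gives
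\[
\delta(\eta)=\zeta^2, \qquad \delta(\zeta)=\eta^4+\beta.
\]
Write $\eta=a+bs$ and $\zeta=c+ds$ with $a,b,c,d \in k$. The two equations become $b=c^2+td^2$ and $d=a^4+t^2b^4+\beta$. Eliminating $b$ yields (\ref{e additive}).
\end{proof}

We finish with a valuation argument familiar from torsors under wound unipotent groups (cf.\ \cite{Oes84}).

\begin{theorem}\label{t points}
Let $v\colon k^\times \to \Z$ be a valuation, and take $t \in k$ such that $v(t)$ is odd and negative. Then every closed point of $S(t,t)$ has even degree over $k$.
\end{theorem}

\begin{proof}
Note that $t \notin k^2$. Suppose first that there is a $k$-rational point. By Lemma \ref{l equation},
\[
d=a^4+t^2c^8+t^6d^8+t
\]
for some $a,c,d \in k$. Consider the non-zero terms on the right. The valuation of $a^4$ is divisible by $4$ and that of $t$ is odd. The valuations of $t^2c^8$ and $t^6d^8$ are congruent modulo $8$ to $2$ and $6$ in some order. So these valuations are pairwise distinct, and $v(d)$ is their minimum. In particular $d \neq 0$ and
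\[
v(d) \leq v(t)<0, \qquad v(d) \leq 6v(t)+8v(d).
\]
The second inequality gives $7v(d) \geq -6v(t)>0$, which contradicts the first.

Now let $k'/k$ be a finite extension of odd degree. It is separable, so $[k':k]=\sum e_if_i$, where $e_i$ and $f_i$ are the ramification indices and the residue degrees of the extensions of $v$. Some $e_i$ is odd, and hence $k'$ has a valuation $v'\colon k'^\times \to \Z$ with $v'(t)$ odd and negative. The formation of $\Ker\theta$ commutes with the flat base change $k'/k$, so $S(t,t)_{k'}$ is the surface attached to the same data over $k'$. By the previous paragraph, it has no $k'$-rational point.
\end{proof}

\subsection{Local equations}

The following description is not needed above. In view of Remark \ref{r conflict}, we record it as a second check that the surface is regular but not geometrically normal.

\begin{example}
Let $\F$ be an algebraically closed field of characteristic two, and let $k=\F(t)$. Then $S(t,0)$ is the generic fibre of the function $t=s^2$ on the threefold $W:=(Q \times_{\F} \A^1_s)/\theta$.

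On the chart $y=1$ we have $x=z^2$ and $D_y=w^2\partial_z+\partial_w+z^2\partial_s$. The functions $a:=z+w^3$, $b:=w^2$ and $c:=s+z^2w$ are killed by $D_y$, and $\F[z,w,s]=\F[a,w,c]$. So this chart of $W$ is $\Spec\F[a,b,c]$, and
\[
t=c^2+b(a^2+b^3)^2.
\]
Every closed fibre is singular along the curve on which $a^2=b^3$.

On the chart $w=1$, put $\lambda:=1+zy^2$. Then $D_w$ sends $x,y,z,s,\lambda$ to $xy^2,y^3,\lambda,x,y^2\lambda$. The functions $a:=x/\lambda$, $b:=y\lambda$ and $c:=s+zx/\lambda$ are killed by $D_w$. Along $\{x=y=z=0\}$, the functions $a,b,c,z$ are \'etale coordinates on the ambient $\A^4$, and the family of cones is $z^2=ab$. So $a,b,c$ are \'etale coordinates on $W$ along the image of the vertices, and
\[
t=c^2+a^3b.
\]
\end{example}

\end{document}
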